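\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\net}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}
\title{Bourgain's discretization problem\\ for superreflexive targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Let $c_Y(X)$ be the least distortion of an
$n$-dimensional normed space $X$ in a Banach space $Y$. We show that,
for superreflexive $Y$, the mesh of a net in the unit ball of $X$ which
is needed to recover $c_Y(X)$ is, in the worst case, singly exponential
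in a power of $n$:
\begin{itemize}
\item For each superreflexive $Y$ there is $C$ such that
$\exp(-n^C)$-nets determine $c_Y(X)$ up to a factor of $2$. The previous
estimate was doubly exponential.
\item There is an equivalent norm on $\ell_2$ for which
$\exp(-n/(20\log n))$-nets do not have this property. There is a
uniformly convex space for which such nets do not determine $c_Y(X)$ up
to any constant factor.
\end{itemize}

\noindent{\bf 2020 Mathematics Subject Classification:} Primary: 46B85;
Secondary: 46B07, 46B09, 46B80

\section{Introduction}

A finite-dimensional normed space $X$ embeds well into a Banach space
$Y$ as soon as all sufficiently fine nets in its unit ball $B_X$ do. This
fact underlies Ribe's theorem \cite{Rib76}, and Ostrovskii \cite{Ost13}
used it to replace finite-dimensional test-spaces by finite graphs of
maximum degree $3$. The return from the graphs to $X$ in \cite{Ost13}
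goes through an ultrapower, so it does not say how fine the nets have to
be. That question is known as Bourgain's discretization problem.

\begin{definition}[\cite{GNS12}]
For a metric space $M$, let $c_Y(M)$ be the infimum of the distortions
of bilipschitz embeddings of $M$ into $Y$. A set is {\it
$\delta$-separated} if the distances between its points are at least
$\delta$. A {\it $\delta$-net} is a maximal $\delta$-separated subset.
For $\ep\in(0,1)$, the {\it discretization modulus}
$\delta_{X\hookrightarrow Y}(\ep)$ is the supremum of those
$\delta\in(0,1)$ for which every $\delta$-net $\net$ in $B_X$ satisfies
$c_Y(\net)\ge(1-\ep)c_Y(X)$. We let $\delta_n(Y)$ be the infimum of
$\delta_{X\hookrightarrow Y}(1/2)$ over all $n$-dimensional $X$.
\end{definition}

\begin{remark}\label{R:Linear}
All spaces are real, $n\ge2$, and $Y$ is infinite-dimensional. The
theorems of John and Dvoretzky give $c_Y(X)\le\sqrt n$. For
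finite-dimensional $X$, the number $c_Y(X)$ does not change if only
linear embeddings are allowed \cite{HM82}. See \cite[Section 1]{GNS12}
for both facts.
\end{remark}

\begin{remark}
The graph $G(X,\delta,1)$ of \cite[Lemma 2.2]{Ost13} is bilipschitz
equivalent, with distortion at most $3$, to a net of mesh $\delta$ in
$B_X$. So the results below also describe which of these graphs detect
$c_Y(X)$.
\end{remark}

The following estimates are known.

\begin{itemize}
\item[{\bf (i)}] Bourgain \cite{Bou87} proved that
$\delta_n(Y)\ge\exp(-n^{Cn})$ for all $Y$. See \cite{GNS12} for the
dependence on $\ep$ and on $c_Y(X)$.

\item[{\bf (ii)}] Giladi, Naor, and Schechtman \cite{GNS12} proved that
$\delta_n(L_p)\ge cn^{-5/2}$ for $1\le p<\infty$. Their proof passes
through Lebesgue-Bochner spaces. Ostrovskii and Randrianantoanina
\cite{OR18} showed that the property of the target which it needs can
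fail.

\item[{\bf (iii)}] The published upper estimates which we know decay only
as a power of $n$. An example is $\delta_n(L_2)\le C/n$; see \cite{GNS12}
and \cite{Nao12}.

\item[{\bf (iv)}] For superreflexive targets, different proofs of {\bf
(i)} were found by means of quantitative affine approximation
\cite{LN13,HLN16,HN19}. They again give doubly exponential estimates.
\end{itemize}

Li and Naor \cite{LN13}, and Hyt\"onen and Naor \cite[Section
1.1]{HN19}, point out that no improvement of Bourgain's estimate is known
even for superreflexive targets. We split this problem into three parts.

\begin{problem}\label{P:Main} Let $Y$ be a superreflexive Banach space.
\smallskip

\noindent{\bf (a)} Does $\delta_n(Y)$ have a singly exponential lower
estimate?
\smallskip

\noindent{\bf (b)} Does it have a polynomial lower estimate, as it does
for $L_p$?
\smallskip

\noindent{\bf (c)} Do nets of polynomial mesh at least determine $c_Y(X)$
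up to a factor depending only on $Y$?
\end{problem}

We answer {\bf (a)} in the affirmative (Theorem \ref{T:Upper}), and {\bf
(b)} and {\bf (c)} in the negative (Theorems \ref{T:Hilbert} and
\ref{T:Unbounded}).

The negative answers are the main part of the paper. Their plan resembles that of
\cite[Sections 3 and 4]{Ost13}. There, dimension-free constants are
obtained in three steps: straight edges are bent, the edges at a vertex
are spread along a path so that each site carries only one of them, and a
general position is found by showing that bad choices are rare. We take
analogous steps with coordinate lines in place of edges. The lines are bent
into helices. The scales of bending are spread along a path, so that each
coordinate is bent at only one scale. The sets which link consecutive
scales are put in general position.

\section{Singly exponential nets suffice for superreflexive targets}

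Pisier \cite{Pis75} proved that for each superreflexive $Y$ there are
$q\in[2,\infty)$ and $\mm\in[1,\infty)$ such that all $Y$-valued
martingales satisfy
\begin{equation}\label{E:Pisier}
\sum_j\E\|M_{j+1}-M_j\|^q\le\mm^q\sup_j\E\|M_j\|^q.
\end{equation}
If $Y$ is isomorphic to a Hilbert space, one can take $q=2$.

\begin{theorem}\label{T:Upper}
Let $Y$ satisfy \eqref{E:Pisier}, let $\dim X=n$, and let $\ep\in(0,1)$.
If
\begin{equation}\label{E:Mesh}
\delta\le\exp\left(-\left(\frac{100\,\mm\,c_Y(X)\sqrt n}{\ep}\right)^q
\log\frac{2n}{\ep}\right),
\end{equation}
then every $\delta$-net $\net$ in $B_X$ satisfies
$c_Y(\net)\ge(1-\ep)c_Y(X)$. In particular,
$\delta_n(Y)\ge\exp(-C(Y)n^q\log n)$.
\end{theorem}

\begin{remark}
The proof follows Bourgain's scheme of differentiating a smoothed
extension. Uniform convexity was brought into this scheme in
\cite{LN13,HLN16,HN19}, and \cite{HLN16,HN19} already contain affine
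approximations in the mean. The doubly exponential loss there comes from
passing to uniform approximation. Our observation is that this passage is
not needed.
\end{remark}

We use Bourgain's almost extension theorem, in the form given in
\cite[Lemma 2.1]{GNS12}; the proof there follows Begun \cite{Beg99}.

\begin{lemma}\label{L:Extension}
Let $0<\kappa<1/8$ and $\delta<\kappa/(4n)$. Let $\net$ be a $\delta$-net
in $B_X$ and let $f:\net\to Y$ be a $1$-Lipschitz injection. Then there is
$F:X\to Y$ which is differentiable and $(1+\kappa)$-Lipschitz on
$\frac12B_X$ and satisfies $\|F(x)-f(x)\|\le9n\delta/\kappa$ for
$x\in\net$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:Upper}]
Put $\kappa=\ep/10$ and $D=(1-\ep)c_Y(X)$, and suppose that
$c_Y(\net)<D$. Then $1<D\le\sqrt n$, and there is $f:\net\to Y$ with
$\|x-y\|/D\le\|f(x)-f(y)\|\le\|x-y\|$. Let
\[R=10nD/\kappa,\qquad J=\left\lceil(2\mm D\sqrt n/\kappa)^q\right\rceil.\]
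We have $\log R\le5\log(2n/\ep)$ and $J+3\le2(2\mm D\sqrt n/\kappa)^q$,
so \eqref{E:Mesh} gives $\delta\le R^{-J-3}$. Take $F$ from Lemma
\ref{L:Extension}. Approximating $x$ and $y$ by points of $\net$, we get
\begin{equation}\label{E:Chords}
\|F(x)-F(y)\|\ge\frac{\|x-y\|}D-\frac{19n\delta}\kappa,
\qquad x,y\in\tfrac14B_X.
\end{equation}

Let $\xi_1,\dots,\xi_{J+1}$ be independent, with $\xi_j$ uniformly
distributed in $R^{-j}B_X$. For $0\le j\le J$ and $\|x\|<1/8$ put
\[F_j(x)=\E F(x+\xi_{j+1}+\dots+\xi_{J+1}),\qquad
M_j=F_j'(\xi_1+\dots+\xi_j).\]
Then $(M_j)$ is a martingale with values in the space of operators
$X\to Y$, and $\|M_j\|\le1+\kappa$.

Apply John's theorem \cite{Joh48} to the ellipsoid of minimal volume
containing $B_X$. It gives a probability measure $\nu$ on the unit sphere
of $X$ such that $\|x^*\|^2\le n\int x^*(a)^2\,d\nu(a)$ for all
$x^*\in X^*$. Hence $\|T\|^q\le n^{q/2}\int\|Ta\|^q\,d\nu(a)$ for every
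operator $T:X\to Y$. Applying \eqref{E:Pisier} to the martingales $(M_ja)$
and integrating in $a$, we obtain
\[\sum_{j=0}^{J-1}\E\|M_{j+1}-M_j\|^q\le(2\mm\sqrt n)^q.\]
So $\E\|M_{j+1}-M_j\|\le\kappa/D$ for some $j<J$. Put $r=R^{-j-1}$.
Conditioning on $\xi_1,\dots,\xi_j$, we find a point $x_0$ such that the
operator $A=F_j'(x_0)$ has the following property: the mean of
$\|F'_{j+1}(x)-A\|$ over $x_0+rB_X$ is at most $\kappa/D$.

Let $a$ be a unit vector and let $h=r/(2n)$. The ball $x_0+(r-h)B_X$ has
at least half of the volume of $x_0+rB_X$. Integrating $F'_{j+1}-A$ along
the segments $[x,x+ha]$ and averaging over the smaller ball, we find a
point $x$ in it with
\[\|F_{j+1}(x+ha)-F_{j+1}(x)-hAa\|\le2\kappa h/D.\]
On the other hand, $\|F_{j+1}-F\|\le3r/(2R)$ on this segment. By
\eqref{E:Chords} and $\delta\le rR^{-3}$,
\[\|F_{j+1}(x+ha)-F_{j+1}(x)\|\ge\frac hD-\frac{19n\delta}\kappa
-\frac{3r}R\ge(1-2\kappa)\frac hD.\]
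Thus $\|Aa\|\ge(1-4\kappa)/D$ for all unit vectors $a$. It follows that
$c_Y(X)\le D(1+\kappa)/(1-4\kappa)<c_Y(X)$, a contradiction.
\end{proof}

\section{Superreflexive targets requiring exponentially fine nets}

From now on we write
\[\delta(n)=\exp\left(-\frac n{20\log n}\right).\]

\begin{theorem}\label{T:Hilbert}
For each $\Lambda\ge1$ there is a Banach space $Y$, isomorphic to
$\ell_2$, with the following property. For all sufficiently large $n$
there is an $n$-dimensional space $X_n$ such that
\[c_Y(X_n)\ge\Lambda\,c_Y(\net)\]
for every $\delta(n)$-separated set $\net\subset B_{X_n}$. The numbers
$c_Y(X_n)$ are bounded. In particular, if $\Lambda>2$, then
$\delta_n(Y)\le\delta(n)$ for all large $n$.
\end{theorem}

For a space isomorphic to $\ell_2$, the answer to Problem
\ref{P:Main}{\bf (c)} is positive by {\bf (ii)}. So that part needs a
different target.

\begin{theorem}\label{T:Unbounded}
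There are a uniformly convex space $Y$ and spaces $X_j$ of dimensions
$n_j\to\infty$ such that $c_Y(X_j)\ge j\,c_Y(\net)$ for every
$\delta(n_j)$-separated set $\net\subset B_{X_j}$.
\end{theorem}

\begin{remark}
For the spaces of Theorem \ref{T:Hilbert} with $\Lambda>2$, Theorem
\ref{T:Upper} gives
\[\frac n{20\log n}\le\log\frac1{\delta_{X_n\hookrightarrow Y}(1/2)}
\le C(Y)\,n\log n.\]
So for $q=2$ the power of $n$ in \eqref{E:Mesh} is exact. We do not
determine the best power for $q>2$, or the best dependence on $c_Y(X)$.
\end{remark}

The following property is an elementary substitute for the
$\theta$-Hilbertian spaces of Pisier \cite{Pis79}. A seminorm is called
{\it Hilbertian} if it satisfies the parallelogram law.

\begin{definition}
Let $0<\alpha\le1$. A Banach space $Y$ has {\it property $(H_\alpha)$} if
for all $y_1,\dots,y_m\in Y$, all $p_i\ge0$ with $\sum p_i=1$, and all
$\kappa<1$, there is a Hilbertian seminorm $h\le\|\cdot\|$ on $Y$ such
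that $h(y_i)^2\ge\kappa p_i^\alpha\|y_i\|^2$ for all $i$.
\end{definition}

Both theorems follow from one construction.

\begin{lemma}\label{L:Main}
For each $\alpha\in(0,1]$ and $\Lambda\ge1$ there is a space $Y$ which
satisfies the conclusion of Theorem \ref{T:Hilbert}, has property
$(H_\alpha)$, and is isometric to $Y\oplus_2\ell_2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:Unbounded} using Lemma \ref{L:Main}]
We start with three facts about $(H_\alpha)$.

(1) It implies $(H_{\alpha'})$ for $\alpha'\ge\alpha$. It also passes to
$\ell_2$-sums: choose a seminorm in each summand and take their
$\ell_2$-sum.

(2) Property $(H_{1/2})$ implies uniform convexity. Indeed, let
$y,z\in B_Y$, $u=(y+z)/2$, and $w=(y-z)/2$. For each $p\in[0,1]$ a
suitable $h$ gives
\[1\ge\tfrac12\left(h(y)^2+h(z)^2\right)=h(u)^2+h(w)^2\ge
\kappa\left(\sqrt p\,\|u\|^2+\sqrt{1-p}\,\|w\|^2\right).\]
Maximizing over $p$ and $\kappa$, we get $\|u\|^4+\|w\|^4\le1$.

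(3) If $\alpha\le1/(4n)$, then each subspace of dimension at most $n$ is
$2$-isomorphic to a Euclidean space. Indeed, take a $\frac14$-net
$y_1,\dots,y_m$ in its unit sphere, with $m\le9^n$, and let $p_i=1/m$.
Since $9^{-1/4}>9/16$, we can have $h(y_i)\ge3/4$ for all $i$. Then
$h\ge1/2$ on the sphere.
\medskip

Now we form a sum in the manner of Figiel \cite{Fig72} and Johnson
\cite{Joh80}. Put $n_0=1$. Suppose that $Y_i$ and $n_i$ have been chosen
for $i<j$. Let $C_j\ge2$ be such that $(\bigoplus_{i<j}Y_i)_2$ is
$C_j$-isomorphic to a Hilbert space. Let $Y_j$ be given by Lemma
\ref{L:Main} with $\alpha=1/(4n_{j-1})$ and $\Lambda=jC_j$. Choose
$n_j>n_{j-1}$ sufficiently large, and let $X_j$ be the corresponding
$n_j$-dimensional space. The space $Y=(\bigoplus_jY_j)_2$ is uniformly
convex by (1) and (2).

Consider a linear embedding of $X_j$ into $Y$. Its components in
$(\bigoplus_{i<j}Y_i)_2$ and in $(\bigoplus_{i>j}Y_i)_2$ take values in
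subspaces which are $C_j$-isomorphic to Hilbert spaces; for the second
component we use (1) and (3). Since $Y_j\oplus_2\ell_2$ is isometric to
$Y_j$, we get $c_{Y_j}(X_j)\le C_j\,c_Y(X_j)$. Therefore
\[c_Y(X_j)\ge j\,c_{Y_j}(\net)\ge j\,c_Y(\net)\]
for every $\delta(n_j)$-separated set $\net\subset B_{X_j}$.
\end{proof}

\section{Proof of Lemma \ref{L:Main}}

We first describe the idea. The coordinates of $X$ are divided into
classes numbered $0,\dots,k+1$. Each coordinate line of class $t$ is
mapped onto a helix of radius $2^{-t}$, which has a straight component and
a circular component. The norms are built from small sets of coordinates,
called links, which join class $t$ to class $t+1$. A link detects long
displacements on its part in class $t$, and short ones on its part in
class $t+1$. General position prevents a linear embedding from moving
links onto other links. Such an embedding then has to use the circular
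component in class $1$, cannot use it in class $k$, and cannot stop using
it in between.
\medskip

\noindent{\bf Convention.} We write $|\cdot|$ for Hilbert norms and
absolute values, $\#$ for cardinality, and $y|_A$ for the restriction of a
vector to a set $A$ of coordinates. A {\it constant} is a number depending
only on $\alpha$ and $\Lambda$.
\medskip

\noindent{\bf Parameters.} For $L\ge1$ let
\[\theta=\tfrac12(4L)^{-1/\alpha},\qquad K=\lceil L/\theta\rceil,\qquad
\rho=4KL,\qquad J=\lceil(2/\alpha)\log_2\rho\rceil.\]
Since $J=O(\log L)$ as $L\to\infty$, we can fix $L$ so that
\begin{equation}\label{E:Gap}
L\ge60\Lambda\sqrt J.
\end{equation}
Let $\eta=\theta(2K^2)^{-1/(2\alpha)}$. Fix an integer $s$ such that
\begin{equation}\label{E:s}
s\ge200\cdot2^J,\qquad\sqrt s\ge80KL/\eta,
\end{equation}
and put $S=s+16K^2s$ and $\tau=\eta/(4KS)$. Let $\mathcal G$ be a finite
$\tau$-dense subset of the disc $\{\gamma\in\mathbb C:|\gamma|\le K\}$.
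\medskip

\noindent{\bf Links.} For each integer $l\ge S$ let $W_l$ be the disjoint
union of {\it classes} $V_{l,0},\dots,V_{l,2^l+1}$, each having $l$
elements. Let $W$ be the disjoint union of all the sets $W_l$ and of a
countably infinite set $W_*$. For $0\le t\le2^l$, a {\it link of type
$(l,t)$} is a triple $e=(P,Q,\gamma)$, where
\[P\subset V_{l,t},\quad\#P=s,\qquad Q\subset V_{l,t+1},\quad\#Q=16K^2s,
\qquad\gamma\in\mathcal G.\]
We put $A_e=P\cup Q$, so that $\#A_e=S$. We also put
$z_e=\mathbf 1_P+\frac1{4K}\mathbf 1_Q$. The restrictions of $z_e$ to $P$
and to $Q$ both have norm $\sqrt s$.

The next lemma is proved in Section \ref{S:Position}.

\begin{lemma}\label{L:Position}
There is a set $E$ of links with the following properties.
\begin{itemize}
\item[{\bf (A)}] $\#(A_e\cap A_{e'})<20$ for distinct $e,e'\in E$.
\item[{\bf (B)}] For each $\Delta\in\mathbb N$ the following holds for all
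sufficiently large $l$. Let $0\le t\le2^l$ and $\gamma\in\mathcal G$. Let
$B\subset V_{l,t}$ and $B'\subset V_{l,t+1}$ have at least $l/\Delta$
elements each. Let $\Gamma(v)$, $v\in B\cup B'$, be pairwise disjoint
subsets of $W$ with $v\in\Gamma(v)$ and $\#\Gamma(v)\le\Delta$. Then $E$
contains a link $e=(P,Q,\gamma)$ of type $(l,t)$ with $P\subset B$ and
$Q\subset B'$ such that, for each $e'\in E\setminus\{e\}$, fewer than $20$
of the sets $\Gamma(v)$, $v\in A_e$, meet $A_{e'}$.
\end{itemize}
\end{lemma}

\noindent{\bf The space $Y$.} Let $H=\ell_2(W;\R\oplus_2\mathbb C)$,
regarded as a real Hilbert space. We write its elements as $y=(y',y'')$,
with $y'$ real and $y''$ complex. Let $e=(P,Q,\gamma)\in E$ be of type
$(l,t)$. Call $A\subset A_e$ {\it large} if $\#(A_e\setminus A)\le s/10$.
For each large $A$ define three Hilbertian seminorms:
\begin{align*}
a_{e,A}(y)&=\min_{\mu\in\R}\big|(y'-\mu z_e)|_A\big|,\\
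b_{e,A}(y)&=\big|(y'-\gamma y'')|_{A\cap P}\big|,\\
c_{e,A}(y)&=\big|y''|_{A\cap Q}\big|.
\end{align*}
We make two exceptions: $b_{e,A}=0$ if $t=0$, and $c_{e,A}=0$ if $t=2^l$.

The square of each of these seminorms equals $\langle Ty,y\rangle$ for an
operator $T$ with $0\le T\le2K^2\Pi_A$, where $\Pi_A$ is the coordinate
projection. Let $\mathcal T$ be the set of all these operators, and let
$\mathcal C$ be the convex hull of $\{T^{1/\alpha}:T\in\mathcal T\}$. We
define $Y$ to be $H$ with the norm
\begin{equation}\label{E:Y}
\|y\|_Y^2=\frac{K^2}{\rho^2}|y|^2+
\sup_{\Omega\in\mathcal C}\langle\Omega^\alpha y,y\rangle.
\end{equation}
The supremum is at most $2K^2|y|^2$, so $Y$ is isomorphic to $\ell_2$. No
link meets $W_*$, so $Y$ is isometric to $Y\oplus_2\ell_2$.

We use the L\"owner--Heinz inequality: $0\le\Omega\le\Omega'$ implies
$\Omega^\alpha\le(\Omega')^\alpha$ \cite[Theorem V.1.9]{Bha97}. Given
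$y_i$ and $p_i$, choose $\Omega_i\in\mathcal C$ almost attaining the
supremum in \eqref{E:Y} for $y_i$. The operator $\Omega=\sum p_i\Omega_i$
belongs to $\mathcal C$ and satisfies
$\Omega^\alpha\ge p_i^\alpha\Omega_i^\alpha$ for each $i$. So the seminorm
$h(y)^2=K^2\rho^{-2}|y|^2+\langle\Omega^\alpha y,y\rangle$ verifies
$(H_\alpha)$.
\medskip

\noindent{\bf The space $X$.} Given a large $n$, let $l$ be the largest
integer with $\#W_l=(2^l+2)l\le n$, and put $k=2^l$. Since $n<6kl$ and
$l\le\log_2n$, we have $2^{-k}\le\exp(-n/(13\log n))$. Put
$\delta_0=5K\sqrt s\,2^{-k}$. For large $n$,
\begin{equation}\label{E:delta}
\delta(n)\ge2\cdot2^{J/2}\delta_0.
\end{equation}
Let $I$ consist of $W_l$ and $n-\#W_l$ points of $W_*$. Let $X=X_n$ be
$\R^I$ with the norm
\begin{equation}\label{E:X}
\|x\|_X=\max\left\{\frac{|x|}\rho,\ \max_{1\le m\le2^J}\
\max_{e_1,\dots,e_m\in E}m^{-\alpha/2}
\big|x|_{A_{e_1}\cup\dots\cup A_{e_m}}\big|\right\},
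\end{equation}
where vectors are extended by zero outside $I$. Since
$|x|/\rho\le\|x\|_X\le|x|$, we have $c_Y(X)\le\rho$.

We shall prove that $c_Y(\net)\le60K\sqrt J$ for every
$\delta(n)$-separated $\net\subset B_X$, and that $c_Y(X)\ge KL$. By
\eqref{E:Gap}, this proves Lemma \ref{L:Main}.
\medskip

\noindent{\bf The embedding of nets.} Put $r_v=2^{-t}$ for
$v\in V_{l,t}$, and $r_v=1$ for $v\in I\cap W_*$. Define $f:X\to Y$ by
\[f(x)_v=\big(x_v,\ r_v\exp(\mathrm{i}x_v/r_v)\big)\quad(v\in I),\qquad
f(x)_v=0\quad(v\notin I).\]
Fix $x,\tilde x\in B_X$, and let $u=x-\tilde x$ and $y=f(x)-f(\tilde x)$.
Then $y'=u$ and $|y_v''|=\varphi_v(u_v)$, where
$\varphi_v(\xi)=2r_v|\sin(\xi/(2r_v))|$. The function $\varphi_v$ is
$1$-Lipschitz and is bounded by $2r_v$. It satisfies
$\varphi_v(\xi)\ge\frac2\pi|\xi|$ for $|\xi|\le\pi r_v$.

First we estimate $\|y\|_Y$ from above. Let
$\Omega=\sum p_iT_i^{1/\alpha}\in\mathcal C$, where $T_i$ comes from a
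link $e_i$. Put $\omega_v=\sum\{p_i:v\in A_{e_i}\}\le1$. Then $\Omega$ is
dominated by the diagonal operator with entries
$(2K^2)^{1/\alpha}\omega_v$. By the L\"owner--Heinz inequality and
$|y_v|^2\le2u_v^2$,
\[\langle\Omega^\alpha y,y\rangle\le4K^2\sum_v\omega_v^\alpha u_v^2.\]
The terms with $\omega_v\le2^{-J}$ contribute at most
$|u|^2/\rho^2\le\|u\|_X^2$ to the sum. For $0\le j<J$ let
$Z_j=\{v:2^{-j-1}<\omega_v\le2^{-j}\}$. Draw $m=2^j$ of the links $e_i$
independently, with probabilities $p_i$. Each point of $Z_j$ is covered
with probability at least $1-\exp(-1/2)>1/3$. So \eqref{E:X} gives
$|u|_{Z_j}|^2\le3\cdot2^{j\alpha}\|u\|_X^2$, and $Z_j$ contributes at most
$3\|u\|_X^2$. Altogether
$\|y\|_Y^2\le(2K^2+4K^2(3J+1))\|u\|_X^2$, whence
\begin{equation}\label{E:UpperLip}
\|y\|_Y\le5K\sqrt J\,\|u\|_X.
\end{equation}

For the estimate from below we need the following lemma.

\begin{lemma}\label{L:Separate}
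Let $e=(P,Q,\gamma)\in E$ be of type $(l,t)$, let $A\subset A_e$ be large,
and let $\sigma=|u|_A|$. If $\sigma\ge\delta_0$, then one of $a_{e,A}(y)$,
$b_{e,A}(y)$, $c_{e,A}(y)$ is at least $\sigma/10$.
\end{lemma}

\begin{proof}
Assume that $a_{e,A}(y)<\sigma/10$. Then $u|_A=\mu z_e|_A+w$, where $w$ is
orthogonal to $z_e|_A$ and $|w|<\sigma/10$. The squared norms of
$z_e|_{A\cap P}$ and $z_e|_{A\cap Q}$ lie in $[0.9s,s]$. Hence
\[\big|\mu z_e|_{A\cap P}\big|\ge0.6\sigma,\qquad
\big|\mu z_e|_{A\cap Q}\big|\ge0.6\sigma,\qquad|\mu|\le\sigma/\sqrt s.\]

Suppose that $\sigma\ge5K\sqrt s\,2^{-t}$. Since $\sigma\le\|u\|_X\le2$,
we have $t\ne0$. Therefore
\[b_{e,A}(y)\ge\big|u|_{A\cap P}\big|-K\cdot2\cdot2^{-t}\sqrt s
\ge0.6\sigma-0.1\sigma-0.4\sigma=\sigma/10.\]

Suppose now that $\sigma<5K\sqrt s\,2^{-t}$. Since $\sigma\ge\delta_0$, we
have $t\ne k$. For $v\in Q$ we get
$|\mu z_e(v)|=|\mu|/(4K)\le2.5\cdot2^{-t-1}<\pi r_v$. By the properties of
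$\varphi_v$,
\[c_{e,A}(y)\ge\tfrac2\pi\big|\mu z_e|_{A\cap Q}\big|-|w|\ge\sigma/10.
\qedhere\]
\end{proof}

Let $\|u\|_X\ge\delta(n)$. If $\|u\|_X=|u|/\rho$, then
$\|y\|_Y\ge K\|u\|_X$. Otherwise the maximum in \eqref{E:X} is attained at
some distinct links $e_1,\dots,e_m$ contained in $W_l$, with $m\le2^J$.
The sets $A_i=A_{e_i}\setminus\bigcup_{j<i}A_{e_j}$ are disjoint. They are
large by {\bf (A)} and \eqref{E:s}. By Lemma \ref{L:Separate} there are
$T_i\in\mathcal T$, supported on $A_i$, such that
\[\langle T_iy,y\rangle\ge\tfrac1{100}\left(\big|u|_{A_i}\big|^2
-\delta_0^2\right).\]
The operator $\Omega=\frac1m\sum T_i^{1/\alpha}\in\mathcal C$ is block
diagonal, so $\Omega^\alpha=m^{-\alpha}\sum T_i$. Using \eqref{E:delta} we
get
\[\|y\|_Y^2\ge\tfrac1{100}\left(\|u\|_X^2-2^J\delta_0^2\right)
\ge\tfrac3{400}\|u\|_X^2.\]
In both cases $\|y\|_Y\ge\|u\|_X/12$. Together with \eqref{E:UpperLip},
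this gives $c_Y(\net)\le60K\sqrt J$.
\medskip

\noindent{\bf Linear embeddings.} Suppose that $c_Y(X)<KL$. By Remark
\ref{R:Linear} there is a linear map $U:X\to Y$ with
\begin{equation}\label{E:U}
\|x\|_X\le\|Ux\|_Y\le KL\|x\|_X.
\end{equation}
We show that this is impossible if $l$ exceeds a constant. By \eqref{E:Y},
\begin{equation}\label{E:UEuclid}
|Ux|\le\rho L\|x\|_X\le\rho L|x|.
\end{equation}
Let $U_v\in H$ be the image of the $v$-th unit vector, and let
$U_{wv}\in\R\oplus\mathbb C$ be the $w$-th coordinate of $U_v$. Write
$U_{vv}=(\lambda_v,\zeta_v)$.

Call $v\in I$ {\it regular} if $|U_v|\le L$. The set $Z$ of irregular
points has fewer than $\rho^22^JS$ elements. Otherwise each vector $x$
with entries $\pm1$ on $Z$ and $0$ elsewhere would have
$\|x\|_X=\sqrt{\#Z}/\rho$. Averaging the square of \eqref{E:UEuclid} over
the signs would then give $\sum_{v\in Z}|U_v|^2\le L^2\#Z$, which is
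false. So, for large $l$, each class of $W_l$ has at least $2l/3$ regular
points.

For regular $v$ put $\Gamma(v)=\{v\}\cup\{w\in W:|U_{wv}|>\tau\}$. Say
that distinct regular points $v,v'$ are {\it in conflict} if
$\Gamma(v)\cap\Gamma(v')\ne\emptyset$ or
$|\langle U_v,U_{v'}\rangle|>\tau$. By regularity and \eqref{E:UEuclid},
for regular $v$ and for all $w\in W$ we have
\[\sum_{w'}|U_{w'v}|^2\le L^2,\qquad\sum_{v'}|U_{wv'}|^2\le3\rho^2L^2,
\qquad\sum_{v'}\langle U_v,U_{v'}\rangle^2\le\rho^2L^4.\]
Hence $\#\Gamma(v)$ and the degrees of the conflict graph are bounded by a
constant $\Delta_0$.

Call a class {\it active} if at least $l/3$ of its regular points satisfy
$|\zeta_v|\ge\theta$. Let $t$ be the largest number in $\{1,\dots,k\}$ for
which $V_{l,t}$ is active, and let $t=0$ if there is no such number. We
claim that there are sets $B\subset V_{l,t}$ and $B'\subset V_{l,t+1}$ of
regular points, with at least $l/\Delta$ elements each, where
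$\Delta\ge\Delta_0$ is a constant, such that:
\begin{itemize}
\item $|\zeta_v|\ge\theta$ on $B$ if $t\ne0$, and $|\zeta_v|<\theta$ on
$B'$ if $t\ne k$;
\item each of the sets $\{U_{vv}:v\in B\}$ and $\{U_{vv}:v\in B'\}$ has
diameter at most $\tau$;
\item no two points of $B\cup B'$ are in conflict.
\end{itemize}
The choice of $t$ gives two sets of at least $l/3$ points with the first
property. The pigeonhole principle in the ball of radius $L$ in
$\R\oplus\mathbb C$ gives subsets of at least $\beta l$ points with the
second property, where $\beta>0$ is a constant. In the first subset choose
a conflict-free set $B$ of $\lfloor\beta l/(2\Delta_0+2)\rfloor$ points.
At least $\beta l/2$ points of the second subset are not in conflict with
$B$. Among them choose a conflict-free set $B'$ of the same size as $B$.
This proves the claim.

Let $(\lambda,\zeta)$ be the value of $U_{vv}$ at some point of $B$, and
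let $\lambda'$ be the value of $\lambda_v$ at some point of $B'$. If
$t\ne0$, then $|\lambda/\zeta|\le L/\theta\le K$, and we choose
$\gamma\in\mathcal G$ with $|\gamma-\lambda/\zeta|\le\tau$. If $t=0$, we
choose any $\gamma\in\mathcal G$. Let $e=(P,Q,\gamma)$ be the link given
by {\bf (B)}. Choose real numbers $p,p'$ with $p\lambda=p'\lambda'$ and
$p^2+(p')^2=1/s$, and put
\[x=p\,z_e|_P+p'z_e|_Q,\qquad y=Ux.\]
Then $\|x\|_X=|x|=1$, $|x_v|\le1/\sqrt s$ for all $v$, and
$\sum|x_v|\le\sqrt S$. Since $A_e$ is conflict-free,
\begin{equation}\label{E:ySize}
|y|^2\le L^2+\tau S\le4L^2.
\end{equation}

We now estimate the seminorms of all links at $y$. Each seminorm of a link
$e'$ is at most $2K|y|_{A_{e'}}|$.

First let $e'\ne e$. By {\bf (B)}, fewer than $20$ points $v\in A_e$
satisfy $\Gamma(v)\cap A_{e'}\ne\emptyset$. For the other $v\in A_e$ we
have $|U_{wv}|\le\tau$ for all $w\in A_{e'}$. Hence
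$|y|_{A_{e'}}|\le20L/\sqrt s+\tau S$. By \eqref{E:s} and the definition of
$\tau$, all seminorms of $e'$ are at most $\eta$ at $y$.

Next consider $e$ itself. Define a vector $\tilde y$ supported on $A_e$ by
\[\tilde y_w=x_w(\lambda,\zeta)\quad(w\in P),\qquad
\tilde y_w=x_w(\lambda',\zeta_w)\quad(w\in Q).\]
For distinct $v,w\in A_e$ we have $w\notin\Gamma(v)$, so
$|U_{wv}|\le\tau$. Together with the second property of $B$ and $B'$, this
gives $|y|_{A_e}-\tilde y|\le\tau S$. Let $A\subset A_e$ be large.
\begin{itemize}
\item We have $\tilde y'=p\lambda z_e$, so $a_{e,A}(\tilde y)=0$.
\item If $t\ne0$, then $b_{e,A}(\tilde y)\le|\lambda-\gamma\zeta|\le\tau L
\le\eta/2$.
\item If $t\ne k$, then $c_{e,A}(\tilde y)\le\theta$.
\end{itemize}
In the excluded cases the corresponding seminorms vanish by definition.
Since $2K\tau S=\eta/2$, we conclude that $a_{e,A}(y)\le\eta$,
$b_{e,A}(y)\le\eta$, and $c_{e,A}(y)\le2\theta$.

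If $T\in\mathcal T$ corresponds to $c_{e,A}$, then $T$ is an orthogonal
projection, and $\langle T^{1/\alpha}y,y\rangle\le4\theta^2$. For all
other $T\in\mathcal T$ we have
$\langle T^{1/\alpha}y,y\rangle\le(2K^2)^{1/\alpha}\eta^2=\theta^2$. So
$\langle\Omega y,y\rangle\le4\theta^2$ for all $\Omega\in\mathcal C$.
H\"older's inequality in an eigenbasis of $\Omega$, together with
\eqref{E:ySize}, gives
\[\langle\Omega^\alpha y,y\rangle\le\langle\Omega y,y\rangle^\alpha
|y|^{2-2\alpha}\le(2\theta)^{2\alpha}(2L)^2=\tfrac14.\]
Also $K^2\rho^{-2}|y|^2\le\frac14$. Thus $\|Ux\|_Y^2\le\frac12$, while
$\|x\|_X=1$. This contradicts \eqref{E:U} and completes the proof of Lemma
\ref{L:Main}.\qed

\section{Links in general position}\label{S:Position}

The links are chosen at random, and we take a union bound over all ways of
moving them. The use of such bounds to exclude operators goes back to
Gluskin \cite{Glu81}.

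\begin{proof}[Proof of Lemma \ref{L:Position}]
A {\it random link} of type $(l,t)$ has $P$, $Q$, and $\gamma$ independent
and uniformly distributed. For a fixed finite set $Z\subset W$ it
satisfies
\begin{equation}\label{E:Hit}
\mathbb P\big(\#(A_e\cap Z)\ge20\big)\le(S\,\#Z/l)^{20}.
\end{equation}

Consider a family of $l^5$ independent random links of type $(l,t)$. Call
it {\it sparse} if, for each nonempty $Z\subset V_{l,t}\cup V_{l,t+1}$
with $\#Z\le\sqrt l$, fewer than $\#Z$ of its members have $20$ or more
points in $Z$. By \eqref{E:Hit}, the family fails to be sparse with
probability at most
\[\sum_{j\ge1}\left(2l\cdot l^5\cdot S^{20}l^{-10}\right)^j.\]
This is at most $1/2$ for $l\ge l_0$, where $l_0\ge S$ is a constant. For
each type $(l,t)$ with $l\ge l_0$ we choose such a family, conditioned on
being sparse, independently for different types. Members with different
indices are regarded as different links. We show that {\bf (B)} holds
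almost surely for the union of these families.

Fix $\Delta$, a large $l$, and $t$. Until the end of the proof, implied
constants may depend on $\Delta$. Let $B,B',\gamma,\Gamma$ be as in {\bf
(B)}. The {\it shadow} of a link $e'$ is the set
\[\{v\in B\cup B':\Gamma(v)\cap A_{e'}\ne\emptyset\}.\]
It has at most $S$ points, because the sets $\Gamma(v)$ are disjoint. Call
a link $(P,Q,\gamma')$ of type $(l,t)$ {\it suitable} if $P\subset B$,
$Q\subset B'$, and $\gamma'=\gamma$. We need a suitable link $e$ such that
$A_e$ has fewer than $20$ points in the shadow of each other link.

We first reduce the problem to finitely many cases. Call a link of type
$(l',t')$ {\it near} if $l'\le l^3$, and {\it far} otherwise. The set
$Z=\bigcup_v\Gamma(v)$ has at most $2\Delta l\le l^{3/2}$ points, and each
class is used by at most two types. By sparseness, at most
$2\#Z\le4\Delta l$ far links have $20$ or more points in $Z$. The shadows
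of the remaining far links have fewer than $20$ points and can be ignored.
The shadows of near links depend on $\Gamma$ only through the
intersections of the sets $\Gamma(v)$ with
$W^0=\bigcup_{l'\le l^3}W_{l'}$.

It is therefore enough to consider the following {\it data}: the sets
$B,B'$, the number $\gamma$, pairwise disjoint sets $\Gamma(v)\subset W^0$
of size at most $\Delta$, and a list of at most $4\Delta l$ subsets of
$B\cup B'$ of size at most $S$. The list replaces the shadows of the far
links. Since $\#W^0\le4^{l^3}$, there are $\exp(O(l^4))$ choices of data.

Fix the data, and condition on the families of all types other than
$(l,t)$. At the cost of a factor $2$ in the probability of failure, we may
assume that the links $e_1,\dots,e_M$ of type $(l,t)$, where $M=l^5$, are
independent random links. For large $l$, each of them is suitable with
probability at least $p=(2\Delta)^{-S}/\#\mathcal G$. By Chernoff's
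inequality, at least $pM/2$ of them are suitable, except with probability
$\exp(-pM/8)$.

Each point of $W^0$ lies in at most $2l^{15}$ links. So only $O(l^{16})$
near links have nonempty shadows. We call the listed sets and the nonempty
shadows of near links of types other than $(l,t)$ the {\it fixed
obstacles}. Say that $e_i$ is {\it blocked from the left} if $A_{e_i}$ has
$20$ or more points in a fixed obstacle or in the shadow of some $e_j$
with $j<i$. Say that it is {\it blocked from the right} if $A_{e_i}$ has
$20$ or more points in the shadow of some $e_j$ with $j>i$.

By \eqref{E:Hit}, conditionally on $e_1,\dots,e_{i-1}$, the link $e_i$ is
blocked from the left with probability at most
\[O(l^{16})\,(S^2/l)^{20}\le1/l.\]
So the probability that at least $pM/4$ links are blocked from the left is
at most $2^Ml^{-pM/4}\le\exp(-M)$. Exposing the links in the reverse order
gives the same estimate for links blocked from the right. Outside the
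three exceptional events, some suitable link is not blocked from either
side.

Summing over the data and over $t$, we see that {\bf (B)} fails for the
given $\Delta$ and $l$ with probability at most
\[(2^l+1)\exp(O(l^4))\cdot2\left(\exp(-pl^5/8)+2\exp(-l^5)\right).\]
These numbers are summable in $l$. By the Borel--Cantelli lemma, {\bf (B)}
holds almost surely for each $\Delta$, and hence for all
$\Delta\in\mathbb N$.

Fix such an outcome. Let $E$ be obtained by deleting every link which has
$20$ or more points in common with another link. Then {\bf (A)} holds.
Since $v\in\Gamma(v)$, a link provided by {\bf (B)} has fewer than $20$
points in common with each other link, so it is not deleted. Thus {\bf
(B)} holds for $E$ as well.
\end{proof}

\end{document}
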